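\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\F}{{\sf F}}
\newcommand{\G}{{\sf G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
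\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{\sf tr}}
\newcommand{\trc}{\operatorname{\sf trc}}
\newcommand{\ch}{\operatorname{\sf ch}}
\newcommand{\id}{\operatorname{\sf id}}

\title{Non-commutative Cartier operator and periods of Calabi-Yau
categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

The periodic cyclic homology $HP_*(A)$ of a smooth and proper DG
algebra $A$ in characteristic $0$ has many features of the de Rham
cohomology of a projective manifold. Its Hodge-to-de Rham spectral
sequence degenerates. This was conjectured by Kontsevich and
Soibelman; Kaledin introduced the non-commutative Cartier operator to
attack the problem in \cite{K1}, and proved the general case in
\cite{K2} (see also \cite{Ma}). In families, the Gauss-Manin
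connection has regular singularities and quasi-unipotent local
monodromy \cite{PVV}. Over a $p$-adic field, $HP_*(A)$ comes from a
de Rham Galois representation \cite{Mt}.

Much less is known about the Betti side. Katzarkov, Kontsevich and
Pantev \cite{KKP} proposed that over $\C$, the space $HP_*(A)$ should
have a natural rational structure making it a Hodge structure. Blanc
\cite{Bl} constructed a candidate, the topological $K$-theory
$K^{top}_*(A)$, and his {\em lattice conjecture} says that the Chern
character $K^{top}_*(A)\otimes\C\to HP_*(A)$ is bijective. It is known
for varieties and their admissible subcategories \cite{Bl}, \cite{Pe},
for many quotient stacks \cite{HLP}, and for connective proper
algebras \cite{Ko}. In these cases, either the geometry is given in
advance, or the problem reduces to a semisimple algebra. A related
question is whether non-commutative families give new differential
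equations, or whether their Gauss-Manin connections already occur in
ordinary algebraic geometry.

\medskip

In this paper we use the Cartier operator to produce Betti classes for
algebras that come with no geometry. There are three results.

The first one, Theorem~\ref{log.main}, holds for every smooth and
proper $A$ in characteristic $0$. A family of perfect $A$-modules over
a smooth affine variety $U$, or any class in $K_m(A\otimes\calo(U))$,
defines differential forms on $U$. We prove that {\em these forms have
at most logarithmic poles at infinity}. Thus a non-zero form of this
kind has a non-zero period.

The second one, Theorem~\ref{one.main}, deduces that every Hochschild
class obtained by multiplying first-order deformations of an
unobstructed object is the leading term of a class in
$K^{top}_*(A)\otimes\C$. For a connected Calabi-Yau algebra of
dimension $n$, one unobstructed object with the $\Ext$-algebra of a
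point suffices to make topological $K$-theory span the extreme Hodge
piece $HH_{-n}(A)$. For $n=2$, one can use instead any object $E$ with
$\dim\Ext^1(E,E)>2\dim\Hom(E,E)$.

The third one, Theorem~\ref{fam.main}, concerns a family of Calabi-Yau
algebras whose generic member has such an object. We prove that {\em
the Picard-Fuchs equations of the categorical volume form have a
non-zero solution which is a period of a family of commutative
varieties}. If the Gauss-Manin connection on $HP_n$ is irreducible
modulo algebraic classes, then over a dense open set {\em it is a
direct summand in the cohomology of a smooth projective family, and
the image of topological $K$-theory is a lattice in every fiber}. If
moreover the Hodge filtration is generated by the volume form, then
the lattice and the filtration form a polarizable variation of Hodge
structure, as expected in \cite{KKP}. The hypothesis on the object is
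infinitesimal. We assume no stability condition, no $t$-structure and
no compactness of any moduli space. The model to keep in mind is a
single unobstructed Lagrangian torus in a smooth and proper Fukaya
category.

We do not prove the lattice conjecture in general. We cannot produce
the required object in an arbitrary algebra, and we prove nothing
about the kernel of the Chern character.

\medskip

The forms we study go back to Mumford \cite{Mu}. They were expressed
through Atiyah classes in \cite{KM}, and constructed for DG categories
in \cite{BD}. The earlier result closest to Theorem~\ref{log.main} is
the trace theorem of Brav, Gao and Wang \cite{BGW}: in a smooth and
proper category in characteristic $0$, nilpotent endomorphisms and
endomorphisms of negative degree have zero trace. Like them, we reduce
modulo a large prime and use the cyclotomic Frobenius together with
Mathew's freeness criterion. Their statement on nilpotent
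endomorphisms follows from our theorem with $U$ the affine line
(Remark~\ref{bgw}).

\section{Outline.}

\subsection{The commutative picture.}

Let $Y$ be a smooth projective variety, and let $\E$ be a perfect
complex on $Y\times U$, with $U$ smooth. The component of its Chern
character in $H^*(Y,\Omega^*_Y)\otimes H^0(U,\Omega^q_U)$ gives a
finite-dimensional space of $q$-forms on $U$. The class of $\E$
extends to $Y\times X$ for any smooth compactification $X\supset U$.
Therefore the forms extend to $X$, and a non-zero one cannot be
exact. So a computation in one tangent space of $U$ can show that some
cycle in $U(\C)$ gives a non-zero class in the cohomology of $Y$.

\subsection{The non-commutative difficulty.}

If $Y$ is replaced by a smooth and proper DG algebra $A$, the forms
still exist, and cycles in $U(\C)$ give classes in
$K^{top}_*(A)\otimes\Q$. What breaks down is the extension to $X$. The
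obstruction lies in a negative $K$-group with supports on the
boundary, and we have no control over this group. Some global input is
necessary: sheaves of finite length on the affine plane form a proper
Calabi-Yau category, and the family of points gives the exact form
$dx\wedge dy$.

\subsection{Plan of the argument.}

We replace the extension by a self-improving estimate. Since $HH_*(A)$
is finite-dimensional, the whole Chern character of a family involves
only finitely many closed forms on $U$. Their poles have order at most
some $N$, and $N$ does not change under reduction modulo $p$. In
characteristic $p$, the Chern character is obtained from its
Hochschild leading term by the inverse Cartier operator. We deduce
that each leading form is the image of a form with poles of order
$\leq N$ under the classical Cartier operator. This operator divides
the order of a pole by $p$, so for $p>N$ only a logarithmic pole is
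left.

Section~\ref{prelim} collects the standard facts that we
need. Section~\ref{cartier} contains the argument in characteristic
$p$, and Section~\ref{logs} proves the theorem on poles. In
Section~\ref{objects} we compute the forms at a point and construct
families on which they do not vanish. The results on lattices and
periods are in Section~\ref{main}.

\section{Cyclic homology.}\label{prelim}

\setcounter{subsection}{-1}
\subsection{Notation.}

DG algebras are $\Z$-graded, modules are right modules, and tensor
products are derived. An algebra $A$ over a commutative ring is {\em
smooth and proper} if it is perfect both as a bimodule and as a
complex. We write $C(B)$ for the Hochschild complex of $B$ over the
ground ring, with its circle action, and $HH_*$, $HC^-_*$, $HP_*$ for
the Hochschild, negative cyclic and periodic cyclic homology. The
periodicity generator $u$ has homological degree $-2$, and we use it
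to identify $HP_i$ with $HP_{i-2}$. For a perfect $A$-module $E$, we
have the trace map $\tr:\Ext^i(E,E)\to HH_{-i}(A)$. The {\em
coefficients} of a tensor $\tau\in M\otimes N$ over a field are the
vectors $(\alpha\otimes\id)(\tau)\in N$, $\alpha\in M^*$. They form a
subspace.

\subsection{The Hodge filtration.}

Call a smooth and proper algebra $A$ {\em split} if $HH_*(A)$ is free
over the ground ring and has a homogeneous basis which lifts to
classes $e_1,\dots,e_r\in HC^-_*(A)$. Over a field, this means that
the Hodge-to-de Rham spectral sequence degenerates. The classes $e_i$
identify $C(A)$ with a sum of shifts of the ground ring with trivial
circle action. Hence the property is stable under base change, and
for any algebra $B$ the external product gives
\begin{equation}\label{kunneth}
H_*(A\otimes B)=\bigoplus_i e_i\cdot H_*(B),\qquad H=HH,\ HC^-,\ HP.
\end{equation}
For split $A$, let $F^i\subset HP_i(A)$ be the image of $HC^-_i(A)$.
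Then $F^{i+2}\subset F^i$ and $F^i/F^{i+2}=HH_i(A)$.

Kaledin's theorem \cite[Theorem 5.4]{K2} says that every smooth and
proper algebra over a field of characteristic $0$ is split.

\begin{lemma}\label{generic}
Let $A$ be smooth and proper over a Noetherian domain $\Lambda$ of
characteristic $0$. Then $A$ becomes split after inverting a non-zero
element of $\Lambda$.
\end{lemma}

\begin{proof}
The complex $C(A)$ is perfect, so we may assume that $HH_*(A)$ is free
of finite rank. The first page of the spectral sequence
$HH_*(A)[u]\Rightarrow HC^-_*(A)$ then embeds into the first page for
the generic fiber. The latter spectral sequence degenerates, and by
induction on the page, so does the former.
\end{proof}

\subsection{Duality.}\label{dual.sub}

Let $A$ be smooth and proper. Tensor product over $A$ defines a functor
$\Perf(A\otimes A^{op})\to\Perf(k)$, where $k$ is the ground ring, and
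hence a pairing $\langle-,-\rangle$ between the homology of $A$ and
that of $A^{op}$. The diagonal bimodule $\Delta$ is the kernel of the
identity functor. Therefore, if $\ch(\Delta)=\sum y_i\cdot y_i'$ with
$y_i\in HP_*(A)$ and $y_i'\in HP_*(A^{op})$, we have
\begin{equation}\label{diag}
y=\sum_i\pm\langle y,y_i'\rangle y_i,\qquad y\in HP_*(A).
\end{equation}
If $A$ is split, the pairing is perfect on $HH_*$ (see \cite{Sh}), and
hence on $HP_*$, where the orthogonal complement of $F^i$ is
$F^{2-i}$.

For any algebra $B$, reversing the order of the factors identifies
$C(B^{op})$ with $C(B)$, with $u$ replaced by $-u$. This {\em
reflection} is natural and compatible with external products. It
preserves the Hodge filtration and takes $\ch(E^\vee)$ to $\ch(E)$,
where $E^\vee=\RHom_B(E,B)$.

\subsection{Forms attached to classes in $K$-theory.}

Let $U=\Spec R$ be smooth of dimension $\leq d$, with $d!$ invertible
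in the ground ring. The map
\begin{equation}\label{hkr}
r_0[r_1|\dots|r_q]\mapsto\frac{1}{q!}\,r_0\,dr_1\wedge\dots\wedge dr_q,
\end{equation}
taken to be zero for $q>d$, is a natural quasiisomorphism of mixed
complexes $C(R)\to(\Omega^*_R,0,d)$; see \cite{L}. In characteristic
$0$, the formula defines a natural map $HH_q(R)\to\Omega^q_R$ for
singular $R$ as well.

Let $A$ be split, and let $x\in K_m(A\otimes R)$, $m\in\Z$. By
\eqref{kunneth}, the Chern character of $x$ in $HC^-_m(A\otimes R)$ is
represented by a finite sum
\begin{equation}\label{cycle}
\sum_i\sum_{j\geq0}e_i\cdot\eta_{ij}u^j,\qquad
\eta_{ij}\in\Omega_R^{m+2j-|e_i|},\quad d\eta_{ij}=0.
\end{equation}
Its image in Hochschild homology is the Dennis trace $D(x)$, and we
denote its image in periodic cyclic homology by $\ch(x)$. We sort
their components by the degree of forms:
$$
D_q(x)\in HH_{m-q}(A)\otimes\Omega^q_R,\qquad
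\ch_q(x)\in HP_{m-q}(A)\otimes H^q_{DR}(U).
$$

\begin{lemma}\label{symbol}
The form $D_q(x)$ is closed, the class $\ch_q(x)$ lies in
$F^{m-q}\otimes H^q_{DR}(U)$, and its image in $HH_{m-q}(A)\otimes
H^q_{DR}(U)$ is the cohomology class of $D_q(x)$.
\end{lemma}

\begin{proof}
The terms of \eqref{cycle} which contain $q$-forms have
$|e_i|=m-q+2j$, and those with $j=0$ make up $D_q(x)$.
\end{proof}

\section{The Cartier operator.}\label{cartier}

In this section, the ground ring is a finite field $\kappa$ of odd
characteristic $p$.

\subsection{Construction.}

We use the Cartier operator of \cite{K1} in its topological form. We
need the following facts about topological Hochschild homology.

The functor $THH$ is symmetric monoidal and carries a multiplicative
Frobenius map $\varphi:THH(B)\to THH(B)^{tC_p}$ \cite[III.2,
IV.2]{NS}. We have $THH_*(\kappa)=\kappa[\sigma]$ with $|\sigma|=2$,
and for $\kappa$-algebras,
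\begin{align*}
THH(B\otimes B')&\cong THH(B)\otimes_{THH(\kappa)}THH(B'),\\
C(B)&\cong THH(B)\otimes_{THH(\kappa)}\kappa;
\end{align*}
see \cite[Section 2]{Ma}. A class $x\in K_m(B)$ has a trace
$\trc(x)\in THH_m(B)$ lifting $D(x)$. The cyclotomic trace lifts it
further to $THH(B)^{hS^1}$. This lift maps to the Chern character in
$HC^-_m(B)$, and its canonical image in $THH(B)^{tC_p}$ is
$\varphi(\trc(x))$; see \cite[Section II.4]{NS}. Finally, by
\cite[Lemma IV.4.12]{NS}, we have
$$
\pi_*C(B)^{tC_p}\cong
HP_*(B)\otimes_{\kappa[u^{\pm1}]}\pi_*\kappa^{tC_p},\qquad
\pi_*\kappa^{tC_p}=\kappa[u^{\pm1},\eps]/(\eps^2),
$$
where $|\eps|=-1$.

\begin{defn}
The map $\Phi:THH_*(B)\to HP_*(B)$ is the composition of $\varphi$,
the natural map $THH(B)^{tC_p}\to C(B)^{tC_p}$, and reduction modulo
$\eps$.
\end{defn}

The map $\Phi$ is additive, natural in $B$, and compatible with
external products. The canonical map $C(B)^{hS^1}\to C(B)^{tC_p}$
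factors through $C(B)^{tS^1}$, so that
\begin{equation}\label{fixed}
\Phi(\trc(x))=\ch(x),\qquad x\in K_m(B).
\end{equation}

\subsection{Commutative algebras.}

Let $R$ be a smooth commutative $\kappa$-algebra. By Hesselholt's
theorem \cite[Theorem B]{He}, we have
$THH_*(R)=\Omega^*_R[\sigma]$, and the map to $HH_*(R)$ sets
$\sigma=0$. Recall that the classical inverse Cartier operator is the
$p$-linear bijection $C^{-1}:\Omega^q_R\to H^q_{DR}(\Spec R)$ given by
$$
C^{-1}(f\,dg_1\wedge\dots\wedge dg_q)=
f^p(g_1\cdots g_q)^{p-1}dg_1\wedge\dots\wedge dg_q.
$$
The following comparison is well known. We include a proof for our
normalization.

\begin{lemma}\label{comm}
If $p>\dim R+1$, then the restriction of $\Phi$ to $\Omega^q_R\subset
THH_q(R)$ is $C^{-1}$, with values in the summand $H^q_{DR}(\Spec
R)\subset HP_q(R)$.
\end{lemma}

\begin{proof}
The composition $R\to THH(R)\to THH(R)^{tC_p}\to R^{tC_p}$ induces
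$f\mapsto f^p$ on $\pi_0$ \cite[Corollary IV.2.4, Example
IV.1.2]{NS}. For $R=\kappa[t]$, the map $HP_0(R)\to R$ is injective,
so $\Phi(t)=t^p$.

The trace of the unit $t\in K_1(\kappa[t^{\pm1}])$ is $\pm dt/t$. By
\eqref{fixed} and Lemma~\ref{symbol}, $\Phi(dt/t)$ is the class of
$dt/t$. Hence $\Phi(dt)=t^{p-1}dt$. The same holds over $\kappa[t]$,
since its de Rham cohomology embeds into that of $\kappa[t^{\pm1}]$.

In general, we may assume $q\leq\dim R$, and by naturality it suffices
to treat the form $t_0\,dt_1\wedge\dots\wedge dt_q$ over
$P=\kappa[t_0,\dots,t_q]$. Its image under $\Phi$ is the external
product of the classes just computed. So it comes from a class in
$HC^-_q(P)$ whose image in $HH_q(P)$ is $t_0^p(t_1\cdots
t_q)^{p-1}dt_1\wedge\dots\wedge dt_q$. There are no higher terms in
$u$, since $\Omega^{q+2j}_P=0$ for $j\geq1$.
\end{proof}

\subsection{Smooth and proper algebras.}

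Let $A$ be smooth, proper and split over $\kappa$. By
\cite[Proposition 3.4]{Ma}, degeneration implies that $THH_*(A)$ is a
finitely generated free $\kappa[\sigma]$-module. Choose a homogeneous
basis $a_1,\dots,a_r$. It reduces to a basis $\overline a_i$ of
$HH_*(A)$, and for every $B$ we have
\begin{equation}\label{thh.kun}
THH_*(A\otimes B)=\bigoplus_ia_i\cdot THH_*(B).
\end{equation}

\begin{lemma}\label{basis}
The classes $\Phi(a_i)$ form a basis of $HP_*(A)$ over
$\kappa[u^{\pm1}]$.
\end{lemma}

\begin{proof}
Write $\trc(\Delta)=\sum a_i\cdot b_i$ with $b_i\in
THH_*(A^{op})$. By \eqref{fixed}, we have
$\ch(\Delta)=\sum\Phi(a_i)\cdot\Phi(b_i)$. By \eqref{diag}, the classes
$\Phi(a_i)$ generate $HP_*(A)$. Since $A$ is split, this module is
free of rank $r$.
\end{proof}

\begin{prop}\label{key}
Let $R$ be a smooth commutative $\kappa$-algebra with $p>\dim R+1$,
and let $x\in K_m(A\otimes R)$. If $\omega$ is a coefficient of
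$D_q(x)$, then $C^{-1}(\omega)$ is a coefficient of $\ch_q(x)$.
\end{prop}

\begin{proof}
Put $q_i=m-|a_i|$. By \eqref{thh.kun}, we can write
$$
\trc(x)=\sum_ia_i\cdot\sum_{j\geq0}\omega_{ij}\sigma^j,\qquad
\omega_{ij}\in\Omega_R^{q_i-2j}.
$$
Then $D(x)=\sum\overline a_i\otimes\omega_{i0}$, so the coefficients
of $D_q(x)$ are spanned by the forms $\omega_{i0}$ with $q_i=q$. For
degree reasons, $\Phi(\sigma)=cu^{-1}$ with $c\in\kappa$. By
\eqref{fixed} and Lemma~\ref{comm},
$$
\ch(x)=\sum_i\Phi(a_i)\cdot\sum_{j\geq0}C^{-1}(\omega_{ij})\,c^ju^{-j}.
$$
By Lemma~\ref{basis}, this is an expansion with respect to a basis of
$HP_*(A)$. If $q_i=q$, the component in $H^q_{DR}$ of the factor at
$\Phi(a_i)$ is $C^{-1}(\omega_{i0})$. Since $C^{-1}$ is $p$-linear,
this proves the claim.
\end{proof}

\section{Logarithmic poles.}\label{logs}

\subsection{A local computation.}

The next lemma is classical.

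\begin{lemma}\label{poles}
Let $X$ be smooth over a perfect field of characteristic $p$, let
$Y\subset X$ be a divisor with simple normal crossings, and let
$0\leq N<p$. If $\eta$ is a closed section of $\Omega^q_X(\log
Y)(NY)$, then $C(\eta)$ is a section of $\Omega^q_X(\log Y)$.
\end{lemma}

\begin{proof}
Since $\Omega^q_X(\log Y)$ is locally free, we may work near a smooth
point of $Y$. Choose \'etale coordinates $t,t_2,\dots,t_d$ such that
$Y$ is given by $t=0$, and put
$\calo'=\calo_X^p[t_2,\dots,t_d]$. There is a unique decomposition
$$
\eta=\sum_{a=-N}^{p-1-N}t^a\Bigl(\alpha_a+\frac{dt}{t}\wedge\beta_a\Bigr),
$$
where $\alpha_a$, $\beta_a$ are forms in $dt_2,\dots,dt_d$ with
coefficients in $\calo'$. The de Rham differential preserves this
decomposition, so each summand is closed. The Lie derivative along
$t\,\partial/\partial t$ acts on the $a$-th summand by $a$. By the
Cartan formula, the summand is exact unless $p$ divides $a$, that is,
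unless $a=0$. The forms $\alpha_0$, $\beta_0$ are regular and closed,
and $C(\eta)=C(\alpha_0)+\frac{dt}{t}\wedge C(\beta_0)$.
\end{proof}

\subsection{The theorem on poles.}

\begin{theorem}\label{log.main}
Let $A$ be a smooth and proper DG algebra over a field $k$ of
characteristic $0$. Let $U=\Spec R$ be a smooth variety over $k$, and
let $X\supset U$ be a smooth compactification whose boundary $Y$ is a
divisor with simple normal crossings. Then for all $m$, $q$ and all
$x\in K_m(A\otimes R)$, we have
$$
D_q(x)\in HH_{m-q}(A)\otimes H^0(X,\Omega^q_X(\log Y)).
$$
\end{theorem}

\begin{proof}
By \cite{To}, $A$ has a smooth and proper model $A_\Lambda$ over a
finitely generated subring $\Lambda\subset k$. We enlarge $\Lambda$ so
that $(\dim U)!$ is invertible, $A_\Lambda$ is split
(Lemma~\ref{generic}), and $(X,Y)$ has a smooth proper model with
relative simple normal crossings and with affine complement $\Spec
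R_\Lambda$. Since $K$-theory commutes with filtered colimits, we may
also assume that $x$ comes from a class $x_\Lambda\in
K_m(A_\Lambda\otimes_\Lambda R_\Lambda)$.

Represent the Chern character of $x_\Lambda$ by a sum
\eqref{cycle}. This involves finitely many closed forms $\eta_{ij}$
over $\Lambda$, so all of them are sections of $\Omega^*(\log Y)(NY)$
for one integer $N\geq0$. After base change to $k$, or to a residue
field of $\Lambda$, the same sum represents the Chern character of the
corresponding class. We have to show that each $\eta_{i0}$ is
logarithmic over $k$.

Assume that $\omega=\eta_{i0}$ is not, and let $q$ be its degree. Then
$\omega$ gives a section of the coherent sheaf $\Omega^q(\log
Y)(NY)/\Omega^q(\log Y)$ which is non-zero on the generic fiber. By
generic flatness, after localizing $\Lambda$ it is non-zero on every
fiber. Choose a closed point of $\Spec\Lambda$ whose residue field
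$\kappa$ has characteristic $p>\max(N,\dim U+2)$, and reduce
everything to $\kappa$.

The reduction of $\omega$ is a coefficient of $D_q(x_\kappa)$. By
Proposition~\ref{key}, $C^{-1}(\omega)$ is a coefficient of
$\ch_q(x_\kappa)$. So it is the class of a $\kappa$-linear combination
$\eta$ of the forms $\eta_{ij}$. Then $\omega=C(\eta)$ is logarithmic
over $\kappa$ by Lemma~\ref{poles}. This is a contradiction.
\end{proof}

\begin{remark}\label{bgw}
Let $f$ be a nilpotent endomorphism of a perfect $A$-module. The
automorphism $1+tf$ gives a class in $K_1(A[t])$ with
$D_1=\pm\tr(f(1+tf)^{-1})\,dt$. The affine line has no non-zero
logarithmic $1$-forms, so $\tr(f)=0$. This is \cite[Theorem
1.3(ii)]{BGW}. The same class shows that Theorem~\ref{log.main} is
false for the proper algebra $k[f]/f^2$.
\end{remark}

By a {\em family} over $U=\Spec R$ we mean a perfect $A\otimes
R$-module $\E$. For smooth $U$, its {\em period map} in degree $q$ is
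the contraction with $\ch_q(\E)$,
$$
\rho_\E:H^q_{DR}(U)^*\to F^{-q}\subset HP_q(A).
$$

\begin{corr}\label{periods}
Let $\alpha\in HH_{-q}(A)^*$ be such that the form $\alpha(D_q(\E))$
on $U$ is non-zero. Then the composition
$$
H^q_{DR}(U)^*\overset{\rho_\E}{\longrightarrow}F^{-q}
\longrightarrow HH_{-q}(A)\overset{\alpha}{\longrightarrow}k
$$
is non-zero.
\end{corr}

\begin{proof}
By Lemma~\ref{symbol}, the composition is the cohomology class of
$\alpha(D_q(\E))$. This form is logarithmic, and the space
$H^0(X,\Omega^q_X(\log Y))$ embeds into $H^q_{DR}(U)$ by
\cite[3.2.13--3.2.14]{De}.
\end{proof}

\section{Families of objects.}\label{objects}

In this section, $k$ is an algebraically closed field of
characteristic $0$, and $A$ is smooth and proper over $k$.

\subsection{The value of the form at a point.}

For a perfect $A$-module $E$, define
$\theta_E:\Lambda^q\Ext^1(E,E)\to HH_{-q}(A)$ by
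$$
\theta_E(\xi_1\wedge\dots\wedge\xi_q)=\frac{1}{q!}\sum_{s\in S_q}
\operatorname{sgn}(s)\tr(\xi_{s(1)}\cdots\xi_{s(q)}).
$$
Let $\E$ be a family over an affine scheme $Z$ of finite type. By
means of \eqref{hkr}, the form $D_q(\E)$ is defined even if $Z$ is
singular. The following formula is familiar from \cite{KM} and
\cite{BD}.

\begin{lemma}\label{value}
Let $z\in Z$ be a closed point, let $E$ be the fiber of $\E$ at $z$,
and let $T_zZ\to\Ext^1(E,E)$ be the Kodaira-Spencer map. Up to a sign
depending only on $q$, the value of $D_q(\E)$ on $\Lambda^qT_zZ$ is
the pullback of $\theta_E$.
\end{lemma}

\begin{proof}
By naturality, we may take $Z=\Spec R$, where $R=k\oplus\m$ and
$\m^2=0$. Let $\Pp$ be the DG category of perfect cofibrant
$A$-modules. Let $\Pp'$ be the DG category of the modules $(M\otimes
R,d+\zeta)$, where $M\in\Pp$ and $\zeta\in\End^1(M)\otimes\m$ is
closed. By the perturbation lemma, such a module is homotopy
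equivalent over $R$ to a finite complex of free modules. Since $A$ is
smooth, it is perfect over $A\otimes R$. Filtering the target by the
powers of $\m$, we see that morphisms in $\Pp'$ compute $\RHom$. Thus
the inclusion $\Pp\otimes R\subset\Pp'$ is a Morita equivalence. The
family $\E$ is represented by $(E\otimes R,d+\xi)$, where
$\xi=\sum\xi_i\otimes t_i$, the $t_i$ form a basis of $\m$, and the
$\xi_i$ represent the Kodaira-Spencer classes.

Grade $C(\Pp\otimes R)$ by weight, giving $\m$ weight $1$. Inserting
the twisting elements in all possible ways,
$$
f_0[f_1|\dots|f_l]\mapsto\sum\pm
f_0[\zeta|\dots|\zeta|f_1|\zeta|\dots|\zeta|f_l|\zeta|\dots|\zeta],
$$
defines a chain map from $C(\Pp')$ to the quotient of $C(\Pp\otimes
R)$ by the weights $>q$. This is the map of \cite[Section 2.4]{PP};
the sum is finite in the quotient. On $C(\Pp\otimes R)$ it is the
projection. The class $D(\E)$ is represented by $\id_\E$, so its
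component of weight $q$ is represented by $\pm\id_E[\xi|\dots|\xi]$,
with $q$ copies of $\xi$.

The K\"unneth isomorphism is inverse to the Alexander-Whitney map. The
only term of the latter with a chain of length $q$ over $R$ is
$$
\pm\sum\xi_{i_1}\cdots\xi_{i_q}\otimes1[t_{i_1}|\dots|t_{i_q}].
$$
The value of a $q$-form at $z$ is its component of weight $q$, and it
remains to apply \eqref{hkr}.
\end{proof}

\subsection{Versal families.}

Say that $E$ is {\em unobstructed} if its deformations extend along
every surjection of Artin local $k$-algebras. Put $c(E)=0$ if $E$ is
unobstructed, and $c(E)=\dim\Ext^2(E,E)$ otherwise.

\begin{prop}\label{versal}
Let $\alpha\in HH_{-q}(A)^*$. Assume that the alternating form
$\alpha\circ\theta_E$ has non-zero restriction to every subspace of
codimension $\leq c(E)$ in $\Ext^1(E,E)$. Then there is a family $\E$
over a smooth affine variety with $\alpha(D_q(\E))\neq0$.
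\end{prop}

\begin{proof}
By \cite[Theorem 3.6, Corollary 3.17]{TV}, the derived stack of
perfect $A$-modules is locally geometric and locally of finite
presentation, and its tangent complex at $E$ is
$\RHom(E,E)[1]$. Choose a smooth map to this stack from a derived
affine scheme of finite presentation, with a point $z$ over $E$. Let
$Z$ be the underlying classical scheme and $\E$ the family on it.

The relative tangent complex of a smooth map has no positive
cohomology. Hence $T_zZ\to\Ext^1(E,E)$ is surjective, and $Z$ has an
obstruction theory at $z$ with values in $\Ext^2(E,E)$. If $E$ is
unobstructed, then $Z$ is smooth at $z$ by the lifting criterion. In
either case, $Z$ has an irreducible component $Z_1$ through $z$ of
dimension at least $\dim T_zZ-c(E)$. We give $Z_1$ its reduced
structure.

Embed $Z$ into an affine space, and extend $\alpha(D_q(\E))$ to a form
$\omega$ on that space. Assume that $\omega$ vanishes on the tangent
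spaces at all smooth points of $Z_1$. Since the Grassmannian is
proper, these spaces have a limit $L\subset T_zZ$ of dimension $\dim
Z_1$, and $\omega$ vanishes on $L$. The image of $L$ in $\Ext^1(E,E)$
has codimension $\leq c(E)$, and this contradicts
Lemma~\ref{value}. So a smooth dense affine open subset of $Z_1$ has
the required property.
\end{proof}

\subsection{Calabi-Yau algebras.}\label{cy.sub}

We say that $A$ is a {\em connected Calabi-Yau algebra of dimension}
$n\geq1$ if $HH^0(A)=k$ and its Serre bimodule $A^*$ is isomorphic to
$A[n]$. Then $HH_{-n}(A)$ is dual to $HH^0(A)$, hence
one-dimensional. For a non-zero $\alpha\in HH_{-n}(A)^*$, the
expression $\alpha(\tr(gf))$ is the Serre duality pairing between
$\Ext^i(E,E')$ and $\Ext^{n-i}(E',E)$. Moreover, $HH_i(A)=0$ for
$|i|>n$ by \cite[Theorem 1.1]{BGW}.

\begin{defn}\label{mobile}
A perfect module $E$ over such an algebra is {\em mobile} if one of
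the following holds:
\begin{enumerate}
\item $\Ext^*(E,E)$ is an exterior algebra on $n$ generators of degree
$1$, and $E$ is unobstructed;
\item $n=2$ and $\dim\Ext^1(E,E)>2\dim\Hom(E,E)$.
\end{enumerate}
\end{defn}

If $E$ has no negative self-extensions, the inequality in (ii) says
that $\chi(E,E)<0$, that is, the Mukai vector of $E$ has positive
square.

\begin{corr}\label{cy.family}
If $A$ has a mobile object, then there is a family $\E$ over a smooth
affine variety with $D_n(\E)\neq0$.
\end{corr}

\begin{proof}
We check the assumption of Proposition~\ref{versal} for $q=n$. In the
first case, $c(E)=0$. The value of $\alpha\circ\theta_E$ on a basis of
$\Ext^1(E,E)$ is $\alpha(\tr(\xi_1\cdots\xi_n))$, and this is non-zero
by Serre duality. In the second case, $\alpha\circ\theta_E$ is a
symplectic form on $\Ext^1(E,E)$. An isotropic subspace has
codimension at least $\frac12\dim\Ext^1(E,E)$, and this exceeds
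$\dim\Ext^2(E,E)=\dim\Hom(E,E)$.
\end{proof}

\section{Lattices and periods.}\label{main}

\subsection{Topological $K$-theory.}

Let $A$ be smooth and proper over $\C$. We recall the construction of
\cite[Section 4]{Bl}. The assignment $\Spec R\mapsto K(A\otimes R)$ is
a presheaf of spectra on affine schemes of finite type. One applies to
it the colimit-preserving realization functor which takes
$\Sigma^\infty U_+$ to $\Sigma^\infty U(\C)_+$, and then inverts the
Bott element. The result is $K^{top}(A)$. The realization can be
computed on smooth schemes, and the Chern character $K^{top}_*(A)\to
HP_*(A)$ is induced by the algebraic Chern character of $A\otimes R$,
the K\"unneth map, and the comparison of de Rham and Betti cohomology
of $\Spec R$. It is functorial in DG functors. For $\Perf(U)$ with $U$
a smooth variety, one gets the topological $K$-theory of $U(\C)$ with
its usual Chern character \cite[Theorem 1.1]{Bl}.

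Denote by $\Gamma_q(A)\subset HP_q(A)$ the image of $K^{top}_q(A)$,
and by $\C\Gamma_q(A)$ its linear span.

\begin{lemma}\label{top}
For any family $\E$ over a smooth affine variety $U$, the period map
$\rho_\E$ in degree $q$ takes values in $\C\Gamma_q(A)$.
\end{lemma}

\begin{proof}
The family gives a map of presheaves $\Sigma^\infty U_+\to
K(A\otimes-)$, and hence a map $\Sigma^\infty U(\C)_+\to
K^{top}(A)$. By construction, its composition with the Chern character
is the class $\ch(\E)\in H^*(U(\C),HP_*(A))$. Rational stable homotopy
groups coincide with rational homology groups. Therefore
$\rho_\E(\gamma)\in\C\Gamma_q(A)$ for all $\gamma\in H_q(U(\C),\Q)$,
and these cycles span $H^q_{DR}(U)^*$.
\end{proof}

\begin{theorem}\label{one.main}
Let $A$ be a smooth and proper DG algebra over $\C$.
\begin{enumerate}
\item For every unobstructed perfect module $E$ and every $q$, the
image of $\theta_E:\Lambda^q\Ext^1(E,E)\to HH_{-q}(A)$ is contained in
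the image of the projection $\C\Gamma_q(A)\cap F^{-q}\to HH_{-q}(A)$.
\item If $A$ is a connected Calabi-Yau algebra of dimension $n$ with a
mobile object, then $K^{top}_n(A)\otimes\C$ surjects onto
$HP_n(A)/F^{2-n}=HH_{-n}(A)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\alpha\in HH_{-q}(A)^*$ be non-zero on the image of
$\theta_E$. Proposition~\ref{versal} gives a family with
$\alpha(D_q(\E))\neq0$. By Corollary~\ref{periods} and
Lemma~\ref{top}, $\alpha$ is non-zero on $\C\Gamma_q(A)\cap
F^{-q}$. This proves (i). For (ii), use Corollary~\ref{cy.family} in
the same way.
\end{proof}

\subsection{The Gauss-Manin connection.}

Let $S$ be a smooth connected affine variety over $\C$. For every DG
algebra over $\calo(S)$, its periodic cyclic homology relative to $S$
carries the Gauss-Manin connection $\nabla$ of Getzler \cite{Ge}; see
also \cite[Section 3]{PVV}. It is functorial, satisfies Griffiths
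transversality, and agrees with the classical connection for smooth
schemes over $S$. It can be obtained from the filtration of the
absolute cyclic complex by the degree of forms on $S$. This
description shows that $\nabla$ is compatible with external products
and with reflection, and that Chern characters are flat.

Let $\A$ be smooth and proper over $\calo(S)$. By
Lemma~\ref{generic}, we may shrink $S$ so that $\A$ is split. Then
$V=HP_n(\A/S)$ is a filtered vector bundle with a flat connection, and
its fiber at $s\in S(\C)$ is $HP_n(\A_s)$. We renumber the Hodge
filtration in the usual way, $\F^j=F^{2j-n}$. For even $n$, let
$V_{alg}\subset V$ be the flat subbundle spanned by the Chern
characters of perfect modules defined over the algebraic closure of
$\C(S)$. For odd $n$, put $V_{alg}=0$.

\begin{theorem}\label{fam.main}
Assume that over some algebraically closed field containing $\C(S)$,
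the algebra $\A$ becomes a connected Calabi-Yau algebra of dimension
$n$ with a mobile object. Then after replacing $S$ with a dense open
subset, the following holds.
\begin{enumerate}
\item There are a smooth affine morphism $U\to S$ and a flat map
$\iota:V\to H^n_{DR}(U/S)$ which takes a generator of the line $\F^n$
to the non-zero class of a logarithmic $n$-form.
\item Assume that the connection on $V/V_{alg}$ is irreducible. Then
$V$ is a flat direct summand in $H^n_{DR}(X/S)$ for a smooth
projective $X\to S$. For every $s\in S(\C)$, the group
$\Gamma_n(\A_s)$ is finitely generated, and the map
$$
\Gamma_n(\A_s)\otimes\C\to HP_n(\A_s)
$$
is an isomorphism. The spaces $\Gamma_n(\A_s)\otimes\Q$ form a local
system $V_\Q$ of flat sections of $V$.
\item Assume in addition that at the generic point of $S$, for $0\leq
j<n$, the space $\F^j$ is spanned by $\F^{j+1}$ and its first
derivatives, together with $V_{alg}$ if $j=n/2$. Then $(V_\Q,\F^*)$ is
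a polarizable variation of pure Hodge structure of weight $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Corollary~\ref{cy.family} gives a family with $D_n\neq0$ over a smooth
affine variety defined over the given field. The variety and the
family descend to a finitely generated $\calo(S)$-subalgebra $B$ of
this field, and we may assume that $B$ is smooth over $\calo(S)$. We
get a family $\E$ over an affine scheme $U$ which is smooth over $B$,
hence over $S$. The form $D_n(\E)$ relative to $S$ is non-zero on the
generic fiber, because its image in the forms relative to $B$ is
non-zero.

If $n$ is even, we enlarge $U$. After shrinking $S$, choose a finite
\'etale cover $S'\to S$, possibly disconnected, and a perfect module
$M$ over $S'$ whose Chern characters at the points above any $s$ span
$(V_{alg})_s$. Let $Q$ be the complement of the diagonal in
${\mathbb P}^1\times{\mathbb P}^1$. This is an affine surface homotopy
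equivalent to ${\mathbb P}^1$, so $Q^{n/2}$ has a line bundle $L$ with
$c_1(L)^{n/2}\neq0$. Add to $U$ the component $S'\times Q^{n/2}$, with
the family $M\boxtimes L$.

Shrink $S$ so that $U$ is the complement of a relative divisor with
simple normal crossings in a smooth projective $X\to S$. Since
$\ch(\E)$ is flat, so is the period map
$$
\rho:H^n_{DR}(U/S)^*\to V.
$$
Its image contains $V_{alg}$. By Corollary~\ref{periods} over the
field $\C(S)$, the image has non-zero projection to $HH_{-n}(\A/S)$.

Put $V'=HP_n(\A^{op}/S)$, and let $\rho'$ be the period map of the
dual family $\E^\vee$. Reflection identifies $V'$ with $V$ as a
filtered flat bundle, and it identifies $\rho'$ with $\pm\rho$. The
pairing of Subsection~\ref{dual.sub} makes $V'$ dual to $V$. Let
$$
\iota(v)=\langle v,\ch_n(\E^\vee)\rangle,\qquad
\iota'(v')=\langle\ch_n(\E),v'\rangle
$$
be the maps from $V$ and $V'$ to $H^n_{DR}(U/S)$ transpose to $\rho'$
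and $\rho$. They are flat. Note that $\iota$ is the component of
degree $n$ of the map induced by the functor
\begin{equation}\label{functor}
\Perf(\A)\to\Perf(U),\qquad E\mapsto E\otimes_\A\E^\vee.
\end{equation}

A generator $v$ of $\F^n=F^n$ is orthogonal to $F^{2-n}V'$. By
Lemma~\ref{symbol}, $\iota(v)$ is the class of the form $\langle
v,D_n(\E^\vee)\rangle$. This form is non-zero, it is logarithmic by
Theorem~\ref{log.main}, and its class is non-zero by
Corollary~\ref{periods}. This proves (i).

\smallskip

Assume now that $V/V_{alg}$ is irreducible. Since $n\geq1$, the
subbundle $V_{alg}$ projects to zero in $HH_{-n}(\A/S)$. So the image
of $\rho$ is strictly larger than $V_{alg}$, and $\rho$ is
surjective. Then $\rho'$ is also surjective, and $\iota$, $\iota'$ are
injective.

Fix $s\in S(\C)$. Tensoring $\E$ with $\E^\vee$ over $\A_s$ gives a
perfect complex on $U_s\times U_s$. Let $c\in H^n(U_s)\otimes
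H^n(U_s)$ be the K\"unneth component of its Chern character. Then
$c=\pm\langle\ch_n(\E),\ch_n(\E^\vee)\rangle$. In other words, up to
sign, $c$ is the image under $\iota'\otimes\iota$ of the tensor in
$V'_s\otimes V_s$ inverse to the pairing. In particular, the two
contractions with $c$ have images $\iota(V_s)$ and $\iota'(V'_s)$.

The class of a perfect complex on $U_s\times U_s$ extends to
$X_s\times X_s$. Hence $c$ is, up to a power of $2\pi i$, the
restriction of a rational class of Hodge type $(n,n)$. It follows that
$\iota(V_s)$ and $\iota'(V'_s)$ are complexifications of rational
Hodge substructures in the image of $H^n(X_s)\to H^n(U_s)$. This image
is a pure Hodge structure of weight $n$ \cite[3.2.17]{De}. Since
$\iota$ is flat, $\iota(V)$ is a subquotient of the polarizable
variation $H^n(X/S)$, and therefore a direct summand.

Apply the functoriality of the Chern character to
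\eqref{functor}. We see that $\iota(\Gamma_n(\A_s))$ lies in the image
of $K^{top}_n(U_s)$ in $H^n(U_s,\C)$. This image is a finitely
generated subgroup of $\lambda H^n(U_s,\Q)$, where $\lambda$ is a
fixed power of $2\pi i$. Since $\iota$ is injective, the group
$\Gamma_n(\A_s)$ is finitely generated, and
$\Gamma_n(\A_s)\otimes\C\to V_s$ is injective. It is surjective by
Lemma~\ref{top}, since $\rho$ is surjective. Comparing dimensions, we
get
$$
\Gamma_n(\A_s)\otimes\Q=\iota^{-1}\bigl(\lambda H^n(U_s,\Q)\bigr).
$$
The right-hand side is a local system, and this proves (ii).

\smallskip

Let $\G^*$ and $\G'^*$ be the filtrations on $V$ and $V'$ induced by
the Hodge filtration of Deligne through $\iota$ and $\iota'$. We have
seen that $(V_\Q,\G^*)$ is a polarizable variation of weight $n$, so
it remains to show that $\F^*=\G^*$. By (i), we have
$\F^n\subset\G^n$. For even $n$, we have $V_{alg}\subset\G^{n/2}$,
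because \eqref{functor} takes Chern characters to Chern
characters. The assumption of (iii) and Griffiths transversality for
$\G^*$ now give $\F^j\subset\G^j$ for all $j$, by descending
induction. By reflection, $V'$ satisfies the same assumption, so that
$\F'^j\subset\G'^j$ as well.

The orthogonal complement of $\F^j$ is $\F'^{n+1-j}$ by
Subsection~\ref{dual.sub}. The orthogonal complement of $\G^j$ is
$\G'^{n+1-j}$, because $c$ has type $(n,n)$. Passing to orthogonal
complements in $\F'^{n+1-j}\subset\G'^{n+1-j}$, we obtain
$\G^j\subset\F^j$. This proves (iii).
\end{proof}

\begin{remark}
By (i), the periods of the logarithmic form $\iota(v)$ are not all
zero, and they satisfy every differential equation satisfied by the
volume form $v\in\F^n$. If $n$ is odd, $V$ is irreducible, and
$\F^j/\F^{j+1}$ has rank $1$ for $0\leq j\leq n$, then the assumption
of (iii) is automatic: otherwise some $\F^{j+1}$ would be a non-zero
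proper flat subbundle. Thus all three parts apply to the irreducible
fourth-order equations attached to one-parameter families of
three-dimensional Calabi-Yau algebras with Hodge numbers $(1,1,1,1)$
and a mobile object.
\end{remark}

\begin{remark}
By \cite{To}, a smooth and proper algebra over any algebraically
closed field containing $\C$, such as a Novikov field, is obtained by
base change from the generic fiber of some family $\A/S$. So
Theorem~\ref{fam.main} does not require an algebraic family to be
given in advance, and the mobile object only has to exist over the
large field.
\end{remark}

\begin{thebibliography}{BGW}

\bibitem[Bl]{Bl} A. Blanc, {\em Topological K-theory of complex
noncommutative spaces}, Compos. Math. {\bf 152} (2016), 489--555.

\bibitem[BD]{BD} C. Brav and T. Dyckerhoff, {\em Relative Calabi-Yau
structures II: shifted Lagrangians in the moduli of objects}, Selecta
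Math. {\bf 27} (2021); arXiv:1812.11913.

\bibitem[BGW]{BGW} C. Brav, Y. Gao and Z. Wang, {\em Calabi-Yau
dimension and Hochschild traces}, arXiv:2612.28036.

\bibitem[De]{De} P. Deligne, {\em Th\'eorie de Hodge, II},
Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

\bibitem[Ge]{Ge} E. Getzler, {\em Cartan homotopy formulas and the
Gauss-Manin connection in cyclic homology}, Israel
Math. Conf. Proc. {\bf 7} (1993), 65--78.

\bibitem[HLP]{HLP} D. Halpern-Leistner and D. Pomerleano, {\em
Equivariant Hodge theory and noncommutative geometry},
Geom. Topol. {\bf 24} (2020), 2361--2433.

\bibitem[He]{He} L. Hesselholt, {\em On the $p$-typical curves in
Quillen's $K$-theory}, Acta Math. {\bf 177} (1996), 1--53.

\bibitem[K1]{K1} D. Kaledin, {\em Non-commutative Cartier operator and
Hodge-to-de Rham degeneration}, arXiv preprint, November 2005.

\bibitem[K2]{K2} D. Kaledin, {\em Spectral sequences for cyclic
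homology}, in Algebra, Geometry, and Physics in the 21st Century,
Progr. Math. {\bf 324}, Birkh\"auser, 2017, 99--129.

\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich and T. Pantev, {\em
Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure
Math. {\bf 78} (2008), 87--174.

\bibitem[Ko]{Ko} A. Konovalov, {\em Nilpotent invariance of
semi-topological K-theory of dg-algebras and the lattice conjecture},
arXiv:2102.01566.

\bibitem[KM]{KM} A. Kuznetsov and D. Markushevich, {\em Symplectic
structures on moduli spaces of sheaves via the Atiyah class},
J. Geom. Phys. {\bf 59} (2009), 843--860.

\bibitem[L]{L} J.-L. Loday, {\em Cyclic homology}, 2nd ed., Springer,
1998.

\bibitem[Ma]{Ma} A. Mathew, {\em Kaledin's degeneration theorem and
topological Hochschild homology}, Geom. Topol. {\bf 24} (2020),
2675--2708.

\bibitem[Mt]{Mt} K. Matsumoto, {\em $p$-adic periods of categories},
arXiv:2612.21650.

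\bibitem[Mu]{Mu} D. Mumford, {\em Rational equivalence of $0$-cycles
on surfaces}, J. Math. Kyoto Univ. {\bf 9} (1969), 195--204.

\bibitem[NS]{NS} T. Nikolaus and P. Scholze, {\em On topological
cyclic homology}, Acta Math. {\bf 221} (2018), 203--409.

\bibitem[Pe]{Pe} A. Perry, {\em The integral Hodge conjecture for
two-dimensional Calabi-Yau categories}, Compos. Math. {\bf 158}
(2022), 287--333.

\bibitem[PVV]{PVV} A. Petrov, D. Vaintrob and V. Vologodsky, {\em The
Gauss-Manin connection on the periodic cyclic homology}, Selecta
Math. {\bf 24} (2018), 531--561.

\bibitem[PP]{PP} A. Polishchuk and L. Positselski, {\em Hochschild
(co)homology of the second kind I}, Trans. Amer. Math. Soc. {\bf 364}
(2012), 5311--5368.

\bibitem[Sh]{Sh} D. Shklyarov, {\em Hirzebruch-Riemann-Roch-type
formula for DG algebras}, Proc. London Math. Soc. {\bf 106} (2013),
1--32.

\bibitem[To]{To} B. To\"en, {\em Anneaux de d\'efinition des
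dg-alg\`ebres propres et lisses}, Bull. London Math. Soc. {\bf 40}
(2008), 642--650.

\bibitem[TV]{TV} B. To\"en and M. Vaqui\'e, {\em Moduli of objects in
dg-categories}, Ann. Sci. \'Ecole Norm. Sup. {\bf 40} (2007),
387--444.

\end{thebibliography}

\end{document}
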